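\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}

\theoremstyle{definition}
\newtheorem{Defn}{Definition}

\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\chf}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Isomorphism theorem for free L\'evy flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 46L54; Secondary 46L55, 60G51, 37A35}

\begin{document}

\begin{abstract}
A free L\'evy process indexed by the real line generates a von Neumann algebra, on which time acts by shifts. We prove that all nontrivial flows of this kind are isomorphic. In particular, the free Poisson process of any rate is an invertible stationary function of the free Brownian motion. This is the free counterpart of Ornstein's theorem on Bernoulli flows. If the jumps are allowed not to commute, the flow is isomorphic to the Brownian one exactly when the algebra of jumps is injective.
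\end{abstract}

\maketitle

\section{Introduction}

This paper is about the isomorphism problem for free L\'evy processes, that is, processes with stationary freely independent increments. Their stochastic calculus was developed in \cite{BS98} for the free Brownian motion and in \cite{Ans00, Ans02} for bounded processes, and their L\'evy--It\^o decomposition was found in \cite{BNT05}. The increments of such a process generate a von Neumann algebra with a trace, and the shift of time is a flow on this algebra. How much of the process does the flow remember? Classically, it does not even distinguish the Brownian motion from the Poisson process. Both generate Bernoulli flows of infinite entropy, and by Ornstein's theorem \cite{Orn73, OW87} there is only one such flow.

Isomorphisms of noncommutative noises which preserve the algebra of each time interval were studied in \cite{HKK04, KS07}. They are rigid enough to separate Poisson from Brownian noise. To our knowledge, the flows themselves have not been classified. By \cite{Yan24}, the algebra which a free L\'evy process generates over a long interval is an interpolated free group factor. Its parameter is infinite for the Brownian motion, and is proportional to the length of the interval for the Poisson process, so its growth rate was a natural candidate for an entropy. The recent solution of the free group factor problem \cite{OAI26} removes this obstruction, and implies that for large $T$ the time-$T$ maps of two such processes are conjugate. That conjugacy is built by cutting the line into intervals of length $T$, and need not commute with the other shifts. Here we prove that the entire flows are conjugate, with no moment assumptions. We also treat noises with noncommuting jumps, where an obstruction with no classical counterpart appears: the flow is Brownian if and only if the algebra of jumps is injective.

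We show that a L\'evy flow and the Brownian flow absorb each other under the free product. Section~\ref{sec:prel} contains the definitions, and Section~\ref{sec:main} the main theorems. In Section~\ref{sec:brown} a Brownian motion is absorbed into an arbitrary L\'evy flow. We owe to \cite{OAI26} the idea of absorbing a free generator by a trace-preserving polynomial vector field which barely moves the other generators, but moves a long word in them by a large amount. No result of that paper is used. Our vector field has to commute with all the shifts and to act in the presence of jumps. We build it from the quadratic variation of \cite{Ans00, Ans02}, and it absorbs one narrow band of frequencies at a time. In Section~\ref{sec:jumps} the jumps are absorbed into the Brownian flow. This is done by a different method, a stationary matching of the jumps with an approximate point process found inside the Brownian flow.

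\section{Preliminaries}
\label{sec:prel}

For free cumulants and for the Marchenko--Pastur law we refer to \cite{NS06}. All von Neumann algebras have separable preduals.

\subsection{Flows}
A \emph{flow} is a von Neumann algebra $\mc{A}$ with a faithful normal trace state $\phi$ and a group $(\sigma_t)_{t \in \R}$ of trace-preserving automorphisms, pointwise continuous in the norm $\norm{\cdot}_2$. Isomorphisms and automorphisms of flows are required to preserve $\phi$ and to commute with $\sigma$. A free product of flows is a flow. For a subalgebra $\mc{N}$, $\dist(y, \mc{N})$ is the distance in $\norm{\cdot}_2$. The following is a version of Elliott's approximate intertwining, cf.\ \cite[Section 2.3]{Ror02}.

\begin{Lemma}
\label{lem:inter}
Let $\mc{N}$ be an invariant von Neumann subalgebra of a flow $\mc{A}$. Suppose that $\mc{A}$ has automorphisms $\theta_j$ such that
\begin{equation*}
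\norm{\theta_j(a) - a}_2 \to 0 \quad (a \in \mc{N}), \qquad \dist(\theta_j(b), \mc{N}) \to 0 \quad (b \in \mc{A}).
\end{equation*}
Then $\mc{N} \cong \mc{A}$. It is enough to check the two conditions on sets whose translates generate $\mc{N}$ and $\mc{A}$, respectively.
\end{Lemma}
\begin{proof}
The elements satisfying either condition form an invariant von Neumann subalgebra; for the second condition, use the conditional expectation onto $\mc{N}$. This gives the last statement.

Choose sequences $a_i$, $b_i$ dense in $\mc{N}$, $\mc{A}$ for $\norm{\cdot}_2$. Let $\Psi_0 = \mathrm{id}$ and $F_0 = \emptyset$. Given an automorphism $\Psi_{n-1}$ and a finite set $F_{n-1} \subset \mc{N}$, choose $\theta = \theta_j$ which moves the elements of $F_{n-1}$ by less than $2^{-n}$, and such that for $i \leq n$ the element $\theta \Psi_{n-1}^{-1}(b_i)$ is within $2^{-n}$ of some $y_{n,i} \in \mc{N}$. Put $\Psi_n = \Psi_{n-1} \theta^{-1}$ and $F_n = F_{n-1} \cup \{a_n, y_{n,1}, \ldots, y_{n,n}\}$. The maps $\Psi_n$ converge pointwise on $\mc{N}$ to a trace-preserving equivariant $\ast$-homomorphism $\Psi$. Since $\norm{\Psi(y_{n,i}) - b_i}_2 \leq 2^{1-n}$, the range of $\Psi$ is all of $\mc{A}$.
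\end{proof}

\subsection{L\'evy flows}
Let $d \in \{0, 1, \ldots, \infty\}$, and let $B$ be a von Neumann algebra, possibly zero, with a faithful normal semifinite trace $\tr$. We call $B$ the \emph{algebra of jumps}. Let $\mc{B} = L^\infty(\R) \bar\otimes B$, with the trace $\Tr = dt \otimes \tr$. The space
\begin{equation*}
\mc{E} = L^2(\R)^{\oplus d} \oplus (\mc{B} \cap L^2(\mc{B}))
\end{equation*}
is a $\ast$-algebra with the product $(h,f)(h',f') = (0, ff')$. It carries the bilinear form $\langle (h,f), (h',f') \rangle = \sum_i \int h_i h_i' + \Tr[ff']$, and we put $\norm{(h,f)}_\infty = \norm{f}$.

For $f \in \mc{E}$, let $X(f)$ be the sum of the creation, annihilation and preservation operators of $f$ on the full Fock space over $\mc{E}$ \cite{GSS92}. The vacuum state $\phi$ is a faithful trace on the algebra they generate. We have $X(f)^\ast = X(f^\ast)$, $\norm{X(f)}_2 = \norm{f}_2$, and $\norm{X(f)} \leq 2 \norm{f}_2 + \norm{f}_\infty$. The operators $X(f)$ are centered, and their free cumulants are
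\begin{equation}
\label{cum}
r_n(X(f_1), \ldots, X(f_n)) = \langle f_1, f_2 \cdots f_n \rangle, \qquad n \geq 2.
\end{equation}

\begin{Defn}
The \emph{L\'evy flow} $\mc{L}(d,B)$ is the von Neumann algebra generated by all $X(f)$, with the automorphisms $\sigma_t(X(f)) = X(f(\cdot - t))$. We denote $\mc{S} = \mc{L}(\infty, 0)$.
\end{Defn}

By \eqref{cum}, functions supported in disjoint time intervals generate free subalgebras, and
\begin{equation*}
\mc{L}(d,B) \ast \mc{L}(d', B') = \mc{L}(d + d', B \oplus B').
\end{equation*}

\subsection{Free L\'evy processes}
Let $\mu$ be a freely infinitely divisible distribution, and $\mu_t$ its free convolution semigroup. A \emph{free L\'evy process} with distribution $\mu$ is a family of self-adjoint operators $Y(I)$, affiliated with a tracial von Neumann algebra and indexed by the intervals $I = [s,t) \subset \R$. It is additive in $I$, disjoint intervals give free operators, and $Y(I)$ has distribution $\mu_{\abs{I}}$. The \emph{flow of $Y$} is the von Neumann algebra generated by $Y$, with $\sigma_t(Y(I)) = Y(I + t)$. Up to isomorphism it depends only on $\mu$.

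\begin{Lemma}
\label{lem:gen}
Let $\mu$ have Gaussian variance $s^2$ and L\'evy measure $\nu$. Then the flow of $Y$ is isomorphic to $\mc{L}(d, L^\infty(\nu))$, where $d = 1$ if $s > 0$ and $d = 0$ otherwise.
\end{Lemma}
\begin{proof}
By the L\'evy--It\^o decomposition \cite{BNT05}, we may take $Y(I)$ to be the limit in measure, as $R \to \infty$, of
\begin{equation*}
Y_R(I) = a_R \abs{I} + X \bigl( \chf_I \otimes (s, x \chf_{\abs{x} \leq R}) \bigr).
\end{equation*}
Here the constants $a_R$ are such that $Y(I) - Y_R(I)$ is compound Poisson, with support projection of trace at most $\abs{I} \nu(\abs{x} > R)$. We have to show that the algebra $\mc{A}$ generated by $Y$ contains every $X(f)$.

Divide $I$ into $N$ equal intervals $I_i$. For a $C^1$ function $g$ with $g(0) = 0$, let $V_N(g, Y)$ be the sum of the orthogonal elements $g(Y(I_i)) - \phi[g(Y(I_i))]$. We claim that, in $L^2$,
\begin{equation}
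\label{var}
\lim_{N \to \infty} V_N(g, Y_R) = X \bigl( \chf_I \otimes (s g'(0), g \chf_{\abs{x} \leq R}) \bigr).
\end{equation}
For $g = x^k$ this limit is the centered diagonal measure $\Delta_k$ of \cite{Ans00}. To check it, apply $Y_R(I_i)^k$ to the vacuum. Up to a scalar and an error of norm $O(1/N)$, only the term with one creation operator and $k-1$ preservation operators remains. For general $g$, both sides are bounded in $L^2$ by a constant times the Lipschitz norm of $g$ on a fixed compact interval, so \eqref{var} follows by polynomial approximation.

Now let $g(x) = (z-x)^{-1} - z^{-1}$ with $z \notin \R$. By the resolvent identity, $g(Y(I_i)) - g(Y_R(I_i))$ has support of trace at most $\abs{I_i} \nu(\abs{x} > R)$. Hence
\begin{equation*}
\norm{V_N(g, Y) - V_N(g, Y_R)}_2^2 \leq 4 \abs{\operatorname{Im} z}^{-2} \abs{I} \nu(\abs{x} > R),
\end{equation*}
and so $X(\chf_I \otimes (s g'(0), g)) \in L^2(\mc{A})$. The map $u \mapsto (s u(0), x u(x))$ is a unitary from $L^2(s^2 \delta_0 + x^2 \nu)$ onto $\C^d \oplus L^2(\nu)$, and it takes $z^{-1}(z-x)^{-1}$ to $(s g'(0), g)$. These functions span a dense subspace by Stieltjes inversion.
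\end{proof}

\subsection{Integration by parts}
For $f, g \in \mc{E}$ put
\begin{equation*}
\Delta(f,g) = X(fg) + \langle f, g \rangle.
\end{equation*}
This is the correction term in the It\^o product formula of \cite{Ans02} for $X(f) X(g)$. Let $\partial_g$ be the derivation, from formal polynomials in the symbols $X(f)$ to their tensor square, with
\begin{equation*}
\partial_g X(f) = \tfrac{1}{2} \bigl( \Delta(f,g) \otimes 1 + 1 \otimes \Delta(g,f) \bigr).
\end{equation*}
As usual, $(y \otimes y') \sharp s = y s y'$.

\begin{Lemma}
\label{lem:ibp}
For every word $P = X(f_1) \cdots X(f_l)$, $\phi[X(g) P] = (\phi \otimes \phi)[\partial_g P]$.
\end{Lemma}
\begin{proof}
Let $P_{<i}$ and $P_{>i}$ be the subwords before and after position $i$. Expand $\phi[X(g) P]$ over noncrossing partitions, and let $i$ be the first position of $P$ in the block of $X(g)$. By \eqref{cum}, the cumulant of this block does not change if $X(g)$ and $X(f_i)$ are merged into the single argument $\Delta(g, f_i)$. Therefore $\phi[X(g) P] = \sum_i \phi[P_{<i}] \phi[\Delta(g, f_i) P_{>i}]$. Using the last position instead, we get $\phi[X(g) P] = \sum_i \phi[P_{<i} \Delta(f_i, g)] \phi[P_{>i}]$. The lemma is the average of these two identities.
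\end{proof}

\section{Isomorphism theorems}
\label{sec:main}

\begin{Thm}
\label{thm:process}
Let $Y$ and $Y'$ be free L\'evy processes whose distributions are not point masses. Then the flows of $Y$ and $Y'$ are isomorphic.
\end{Thm}

\begin{Thm}
\label{thm:flow}
Let $(d,B) \neq (0,0)$. The flow $\mc{L}(d,B)$ is isomorphic to $\mc{S}$ if and only if $B$ is injective.
\end{Thm}

Both theorems follow from three propositions. The first is proved in Section~\ref{sec:brown}, and the other two in Section~\ref{sec:jumps}.

\begin{Prop}
\label{prop:brown}
If $(d,B) \neq (0,0)$, then $\mc{L}(d,B) \ast \mc{S} \cong \mc{L}(d,B)$.
\end{Prop}

\begin{Prop}
\label{prop:jumps}
If $B$ is injective, then $\mc{L}(0,B) \ast \mc{S} \cong \mc{S}$.
\end{Prop}

\begin{Prop}
\label{prop:solid}
If $B$ is not injective, then $\mc{L}(d,B)$ and $\mc{S}$ are not isomorphic even as von Neumann algebras.
\end{Prop}

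\begin{proof}[Proof of Theorems \ref{thm:process} and \ref{thm:flow}]
For injective $B$,
\begin{equation*}
\mc{L}(d,B) \cong \mc{L}(d,B) \ast \mc{S} = \mc{L}(0,B) \ast \mc{S} \cong \mc{S}.
\end{equation*}
Together with Proposition~\ref{prop:solid} this gives Theorem~\ref{thm:flow}. Theorem~\ref{thm:process} follows by Lemma~\ref{lem:gen}, since $L^\infty(\nu)$ is injective.
\end{proof}

\begin{Cor}
Let $(\mc{A}, \sigma)$ be the flow of one free Brownian motion, and let $\mu$ be freely infinitely divisible and not a point mass. Then $\mc{A}$ is generated by a free L\'evy process $Y$ with distribution $\mu$ such that $\sigma_t(Y(I)) = Y(I+t)$ for all $t$ and $I$.
\end{Cor}

\begin{Remark}
An isomorphism from the Poisson flow to the Brownian flow cannot preserve the algebras of intervals. Otherwise the centered Poisson increments would become vectors $y(I)$ in the Fock space over $L^2(I)$, additive in $I$. For $n \geq 2$ the $n$-particle component of $y(I)$ would then be supported on the diagonal of $I^n$, and so would vanish. Thus $y(I)$ would be semicircular.
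\end{Remark}

\section{Absorption of Brownian motion}
\label{sec:brown}

Fix $\mc{L} = \mc{L}(d,B)$ with $(d,B) \neq (0,0)$, and let $\mc{A} = \mc{L} \ast \mc{L}(1,0) = \mc{L}(d+1, B)$. We reserve the notation $X(f)$ for $\mc{L}$, and write $S(k)$, $k \in L^2(\R)$, for the additional Brownian coordinate. For $\eta$ in that coordinate, $\partial_\eta X(f) = 0$ and $\partial_\eta S(k) = \langle k, \eta \rangle 1 \otimes 1$. The main step is to move a narrow band of frequencies of $S$ close to $\mc{L}$.

\begin{Prop}
\label{prop:band}
There is a constant $C$, depending only on $\mc{L}$, with the following property. Let $\eta, k$ be real Schwartz functions, with $\eta$ even and $\eta \ast k = k$. Then $\mc{A}$ has automorphisms $\theta_j$ such that
\begin{enumerate}
\item $\norm{\theta_j(a) - a}_2 \to 0$ for all $a \in \mc{L}$,
\item $\theta_j(S(k')) = S(k')$ for all Schwartz functions $k'$ with $\eta \ast k' = 0$,
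\item $\limsup_j \dist(\theta_j(S(k)), \mc{L}) \leq C \norm{\eta}_2 \norm{k}_2$.
\end{enumerate}
\end{Prop}

\subsection{Long words}
If $d > 0$, let $\xi$ be a real unit vector in $\C^d$. Otherwise let $\xi$ be a positive multiple of a projection in $B$, with $\tr[\xi^2] = 1$. Put
\begin{equation*}
\psi_t = \chf_{[t,t+1)} \otimes \xi, \qquad x(t) = X(\psi_t), \qquad G(u) = \max(1 - \abs{u}, 0).
\end{equation*}
Then $\phi[x(s) x(t)] = \phi[\Delta(\psi_s, \psi_t)] = G(s-t)$, the operators $\Delta(\psi_s, \psi_t)$ are uniformly bounded, and $\int G^l = 2/(l+1)$.

Fix integers $n \geq 2$, $m \geq 1$ and $\Lambda \geq 2$. For $1 \leq \omega \leq m$ and $1 \leq i \leq n$ define the \emph{lags}
\begin{equation*}
\tau_{\omega, i} = \Lambda \, 2^{(\omega - 1) n + i}, \qquad \tau_{-\omega, i} = \tau_{\omega, n+1-i}.
\end{equation*}
From now on $\omega$ runs over $\pm 1, \ldots, \pm m$. Each lag occurs for two index pairs, and the sum of two lags determines them up to order. Let
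\begin{equation*}
w_\omega(t) = x(t + \tau_{\omega,1}) \cdots x(t + \tau_{\omega, n}) = a_{\omega, i}(t) \, x(t + \tau_{\omega, i}) \, b_{\omega, i}(t),
\end{equation*}
where $a_{\omega,i}$ and $b_{\omega,i}$ are the subwords before and after position $i$. Note that $w_{-\omega} = w_\omega^\ast$. For $k \in L^1(\R)$ put
\begin{equation*}
W(k) = \gamma \sum_\omega \int k(t) w_\omega(t) \, dt \in \mc{L}, \qquad \gamma^2 = \frac{n+1}{4m}.
\end{equation*}
All such integrals are taken in $L^2(\mc{A})$.

\subsection{The vector field}
Write $\eta_t = \eta(\cdot - t)$. For a word $P$ in the symbols $X(f)$ and $S(k)$, define
\begin{equation}
\label{delta}
\delta P = \frac{\gamma}{n} \sum_{\omega, i} \int \Bigl( \partial_{\psi_{t + \tau_{\omega,i}}} P \, \sharp \, \bigl( b_{\omega,i}(t) S(\eta_t) a_{\omega,i}(t) \bigr) - \partial_{\eta_t} P \, \sharp \, w_\omega(t) \Bigr) dt.
\end{equation}
This is a derivation commuting with the shifts, and the symmetry $\omega \mapsto -\omega$ shows that it commutes with the adjoint. On the generators,
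\begin{equation}
\label{gens}
\delta S(k) = - W(\eta \ast k), \qquad \delta X(f) = \frac{\gamma}{n} \sum_{\omega, j} \int \partial_{\psi_u} X(f) \, \sharp \, y_{\omega,j}(u) \, du,
\end{equation}
where
\begin{equation*}
y_{\omega,j}(u) = b_{\omega,j}(u - \tau_{\omega,j}) \, S(\eta_{u - \tau_{\omega,j}}) \, a_{\omega,j}(u - \tau_{\omega,j}).
\end{equation*}

To specify a domain, call $X(f)$ a \emph{letter} if $f$ is supported in a time interval of length $1$ and $\norm{f}_2, \norm{f}_\infty \leq 1$. Call $S(k)$ a letter if $\norm{k}_1, \norm{k}_2 \leq 1$. Let $\mc{P}$ be the set of integrals, with respect to finite complex measures, of measurable families of words of bounded length in the letters. It is a dense invariant $\ast$-subalgebra of $\mc{A}$, and it contains $W(k)$. Trace-preserving polynomial vector fields for semicircular systems were studied in \cite{Voi02}. The next lemma says that $\delta$ is such a field.

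\begin{Lemma}
\label{lem:flow}
The map $\delta$ is well defined on $\mc{P}$. Its closure in $L^2(\mc{A})$ generates a group $(\alpha_r)_{r \in \R}$ of automorphisms of the flow $\mc{A}$.
\end{Lemma}
\begin{proof}
We first show that $\phi[\delta P] = 0$ for every word $P$. Consider the integrand in \eqref{delta} for fixed $\omega, i, t$, and abbreviate it as
\begin{equation*}
\partial_g P \sharp (b S(\eta) a) - \partial_\eta P \sharp (a X(g) b).
\end{equation*}
The letters of $a$ and $b$ are supported away from $g$, so $\partial_g a = \partial_g b = 0$. Apply Lemma~\ref{lem:ibp} to $S(\eta)$ in the trace of the first term, and to $X(g)$ in the trace of the second. Each trace becomes a sum over pairs consisting of a letter $X(f)$ and a letter $S(k)$ of $P$. For such a pair, rotate $P$ cyclically to the form $X(f) U S(k) V$, and write $\partial_g X(f) = \sum y \otimes y'$. The contribution of the pair to the first trace is
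\begin{equation*}
\langle k, \eta \rangle \sum \phi[a y' U] \, \phi[V y b].
\end{equation*}
Its contribution to the second trace comes from $\langle k, \eta \rangle \phi[X(g) \, b V X(f) U a]$, and equals $\langle k, \eta \rangle \sum \phi[b V y] \, \phi[y' U a]$. The two agree.

It follows that $\phi[\delta(P) Q] = - \phi[P \delta(Q)]$ for formal integrals of words $P, Q$. So $\delta P$ vanishes whenever $P$ represents the zero operator, and $\delta$ is a well-defined skew-symmetric operator on $\mc{P}$.

By \eqref{gens}, $\delta$ takes each letter to an integral of words of length at most $n+1$, with respect to a measure of total variation at most $K$. Here $K$ does not depend on the letter. Letters have operator norm at most $3$. So for a word $P$ of length $l$,
\begin{equation*}
\norm{\delta^j P} \leq 3^{l + jn} K^j \prod_{i=0}^{j-1} (l + in) \leq 6^l (2 \cdot 3^n n K)^j j!.
\end{equation*}
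Thus there is $r_0 > 0$ such that $\alpha_r(P) = \sum_j r^j \delta^j P / j!$ converges in operator norm for all $P \in \mc{P}$ and $\abs{r} < r_0$. By Nelson's theorem on analytic vectors, the closure of $\delta$ generates a unitary group $U_r$, which extends these maps and commutes with $\sigma$. The Leibniz rule gives $\alpha_r(PQ) = \alpha_r(P) \alpha_r(Q)$, that is, $U_r P U_r^\ast = \alpha_r(P)$ as left multiplication operators. So $U_r$ normalizes $\mc{A}$ for $\abs{r} < r_0$, and hence for all $r$.
\end{proof}

\subsection{Estimates}
Let $G_n = G^n / \int G^n$. This is an approximate identity as $n \to \infty$.

\begin{Lemma}
\label{lem:est}
Let $k, \eta$ be as in Proposition~\ref{prop:band}, and let $X(f)$ be a letter. Then
\begin{align}
\limsup_{\Lambda \to \infty} \norm{\delta X(f)}_2 &\leq C \norm{\eta}_2 \, n^{-1/2}, \label{est1} \\
\limsup_{\Lambda \to \infty} \norm{\delta W(k) - S(G_n \ast k)}_2 &\leq C \norm{\eta}_2 \norm{k}_2 + C' m^{-1/2}. \label{est2}
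\end{align}
The constant $C$ depends only on $\xi$, and $C'$ depends only on $\xi, n, k, \eta$.
\end{Lemma}
\begin{proof}
We use two consequences of freeness. For $y, y', z, z' \in \mc{L}$ and real $h, h'$,
\begin{equation}
\label{free1}
\phi[(y S(h) z)^\ast \, y' S(h') z'] = \phi[y^\ast y'] \, \langle h, h' \rangle \, \phi[z^\ast z'].
\end{equation}
If $y_i, y_i' \in \mc{A}_i$, where $\mc{A}_1, \ldots, \mc{A}_l$ are free, then
\begin{equation}
\label{free2}
\phi[(y_1 \cdots y_l)^\ast \, y_1' \cdots y_l'] = \prod_i \phi[y_i^\ast y_i'].
\end{equation}

Each factor in the integrands below has a \emph{location}, which is an integer combination of lags. For fixed values of the variables of integration, the factor lives at a bounded distance from its location. As $\Lambda \to \infty$, factors from $\mc{L}$ with different locations are eventually free. By \eqref{free1}, terms whose factors $S$ have different locations become orthogonal. The integrands are dominated uniformly in $\Lambda$, so we may use these facts under the integral sign.

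\emph{Proof of \eqref{est1}.} In \eqref{gens}, $u$ ranges over an interval of length $2$. In the term with index $(\omega, j)$, the factor $\Delta$ and the $n-1$ factors $x$ have distinct locations. By \eqref{free1} and \eqref{free2}, the upper limit of the squared norm of this term is at most
\begin{equation*}
C \norm{\eta}_2^2 \iint G(u - u')^{n-1} \, du \, du' \leq 4 C \norm{\eta}_2^2 / n.
\end{equation*}
The factor $S$ has location $-\tau_{\omega,j}$, so the terms form $mn$ asymptotically orthogonal pairs. Since $(\gamma^2 / n^2) \cdot mn \leq 1/2$, we obtain \eqref{est1}.

\emph{Proof of \eqref{est2}.} By the Leibniz rule, $\delta W(k) = \frac{\gamma^2}{n} \sum T_{\omega, i; \omega', j}$, where
\begin{equation*}
T_{\omega, i; \omega', j} = \int_\R \int_{-1}^1 k(t) \, a_{\omega,i}(t) \, \tfrac{1}{2} \bigl( \Delta y + y \Delta \bigr) \, b_{\omega,i}(t) \, du \, dt.
\end{equation*}
Here $s = t + \tau_{\omega,i}$, $\Delta = \Delta(\psi_s, \psi_{s+u})$ and $y = y_{\omega', j}(s + u)$. The factor $S$ has location $\tau_{\omega,i} - \tau_{\omega',j}$. Call the term \emph{diagonal} if this location is $0$.

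In a term which is not diagonal, the other factors have the locations
\begin{equation*}
\tau_{\omega, l} \quad (1 \leq l \leq n), \qquad \tau_{\omega', l} - \tau_{\omega', j} + \tau_{\omega, i} \quad (l \neq j).
\end{equation*}
These are all distinct, because the sum of two lags determines them. Apply \eqref{free1} and \eqref{free2} to each of the two halves of the integrand. The upper limit of the squared norm of the term is at most
\begin{equation*}
C \norm{\eta}_2^2 \int \abs{k(t) k(t')} \, G(t - t')^{n-1} \, G(t - t' + u - u')^{n-1} \, du \, du' \, dt \, dt',
\end{equation*}
which is at most $8 C \norm{\eta}_2^2 \norm{k}_2^2 / n^2$. There are fewer than $4 m^2 n^2$ such terms, and at most four of them share a location of $S$. Since $(\gamma^4/n^2) \cdot 16 m^2 n^2 / n^2 \leq 4$, these terms contribute a constant times $\norm{\eta}_2 \norm{k}_2$ to \eqref{est2}.

In a diagonal term, $(\omega', j)$ is either $(\omega, i)$ or $(-\omega, n+1-i)$. Let $Q$ be the orthogonal projection onto the space of all $S(h)$, so that $Q(y S(h) z) = \phi[y] \phi[z] S(h)$ for $y, z \in \mc{L}$. In the first case $Q T = 0$, since each of the $n - 1 \geq 1$ locations other than $\tau_{\omega,i}$ carries a single centered factor on each side of $S$. In the second case
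\begin{equation*}
y = a_{\omega,i}(t+u)^\ast \, S(\eta_{t+u}) \, b_{\omega,i}(t+u)^\ast,
\end{equation*}
and \eqref{free2} gives
\begin{equation*}
Q T = \iint k(t) G(u)^n S(\eta_{t+u}) \, du \, dt = S(G^n \ast k).
\end{equation*}
There are $2mn$ terms of the second kind, and $2 m \gamma^2 = 1 / \int G^n$. So the projections $QT$ of the diagonal terms contribute exactly $S(G_n \ast k)$.

Finally, for $1 \leq \omega \leq m$ let $D_\omega$ be the sum of the $4n$ diagonal terms whose first index is $\pm \omega$. Its norm is bounded independently of $m$ and $\Lambda$. Its factors from $\mc{L}$ have locations $\tau_{\omega, l}$, and these sets are disjoint for different $\omega$. By \eqref{free1}, the vectors $(1 - Q) D_\omega$ are asymptotically orthogonal. They contribute at most a constant times $(\gamma^2 / n) \sqrt{m}$, which is $C' m^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:band}]
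Put $\theta = \alpha_{-\pi/2}$. Part (2) is clear from \eqref{gens}. We have $\norm{\theta(X(f)) - X(f)}_2 \leq \frac{\pi}{2} \norm{\delta X(f)}_2$. Also $\delta S(k) = -W(k)$, so with $Z = \delta W(k) - S(k)$,
\begin{equation*}
\frac{d}{dr} \alpha_r \bigl( \cos r \cdot S(k) + \sin r \cdot W(k) \bigr) = \sin r \cdot \alpha_r(Z).
\end{equation*}
Integrating from $0$ to $\pi/2$ gives $\norm{\theta(S(k)) - W(k)}_2 \leq \norm{Z}_2$. Recall that $W(k) \in \mc{L}$.

Fix a countable set of letters generating $\mc{L}$. To define $\theta_j$, take $n = j + 1$, then $m$ so large that $C' m^{-1/2} < 1/j$. Then take $\Lambda$ so large that the bounds \eqref{est1}, for the first $j$ letters, and \eqref{est2} hold to within $1/j$. Since $G_n \ast k \to k$ in $L^2$, parts (1) and (3) follow.
\end{proof}

\subsection{Combining the bands}
The errors made in different bands are orthogonal, and so they do not accumulate.

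\begin{proof}[Proof of Proposition \ref{prop:brown}]
Let $S^{(1)}, S^{(2)}, \ldots$ be the coordinates of $\mc{S}$, and $g(t) = e^{-t^2}$. The translates of the elements $S^{(i)}(g)$ generate $\mc{S}$. Fix a finite set $F \subset \mc{L}$, an integer $J$, and $0 < \eps < 1$. By Lemma~\ref{lem:inter} it suffices to find an automorphism $\theta$ of $\mc{L} \ast \mc{S}$ which moves the elements of $F$ by less than $\eps$, and such that $\dist(\theta(S^{(i)}(g)), \mc{L}) \leq C'' \eps$ for $i \leq J$, where $C''$ depends only on $\mc{L}$.

Approximate $g$ within $\eps$ in $L^2$ by a finite sum $\sum_a k_a$ of nonzero real Schwartz functions, with $\hat{k}_a$ supported in $I_a \cup -I_a$. Here the $I_a$ are disjoint compact intervals in $(0, \infty)$ of length at most $\eps^2$. Choose real even Schwartz functions $\eta_a$ with $\eta_a \ast k_a = k_a$, $\eta_a \ast k_{a'} = 0$ for $a' \neq a$, and $\norm{\eta_a}_2 \leq \eps$.

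Go through the finitely many pairs $(i,a)$ with $i \leq J$ in any order. For each pair, take an automorphism from Proposition~\ref{prop:band} for $S^{(i)}$, $\eta_a$, $k_a$, and extend it by the identity on the other coordinates. It fixes $S^{(i')}(k_{a'})$ for all the other pairs, and moves $S^{(i)}(k_a)$ to within $(C + 1) \eps \norm{k_a}_2$ of some $y_{i,a} \in \mc{L}$. We may choose it to move the elements of $F$, and the elements $y$ of the earlier steps, as little as we wish. The composition $\theta$ of these automorphisms then moves $F$ by less than $\eps$, and
\begin{equation*}
\norm{(1 - E) \theta(S^{(i)}(k_a))}_2 \leq (C + 2) \eps \norm{k_a}_2,
\end{equation*}
where $E$ is the conditional expectation onto $\mc{L}$. Both $E$ and $\theta$ commute with $\sigma$. So for fixed $i$, the vectors on the left lie in disjoint spectral subspaces of $\sigma$, and are orthogonal. Therefore
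\begin{equation*}
\dist(\theta(S^{(i)}(g)), \mc{L}) \leq \eps + (C+2) \eps \, \Bigl\Vert \sum_a k_a \Bigr\Vert_2 \leq C'' \eps. \qedhere
\end{equation*}
\end{proof}

\section{Absorption of jumps}
\label{sec:jumps}

A free Poisson variable has the form $c^\ast f c$ with $c$ circular. We will exchange $c$ with a circular element belonging to the Brownian flow.

\subsection{Circular elements over a base}
We recall the construction of \cite{Shl99}. Let $A$ be a von Neumann algebra with a faithful normal semifinite trace $\Tr$, and $\mc{H}$ a Hilbert $A$-bimodule. The algebra $A \langle \mc{H} \rangle$ is generated, on the Fock space of $\mc{H} \oplus \overline{\mc{H}}$, by $A$ and the circular elements $c(\xi)$, where $\xi$ runs over the left and right bounded vectors of $\mc{H}$. It has a faithful normal conditional expectation $E$ onto $A$, and $\Tr \circ E$ is a trace, again denoted $\Tr$. The map $c$ is $A$-bimodular, $\norm{c(\xi)}_2 = \norm{\xi}$, and
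\begin{equation*}
\norm{c(\xi)} \leq \norm{E[c(\xi)^\ast c(\xi)]}^{1/2} + \norm{E[c(\xi) c(\xi)^\ast]}^{1/2}.
\end{equation*}
Moments are given by the Wick formula, a sum over the noncrossing pairings which join each $c$ to a $c^\ast$, and they determine the algebra. Consequently, a trace-preserving flow on $A$, together with a compatible unitary group on $\mc{H}$, extends to $A \langle \mc{H} \rangle$. An equivariant unitary map of bimodules induces an equivariant isomorphism which is the identity on $A$.

For invariant projections $e, f \in A$, let $\mc{H}(e,f) = L^2(A) e \otimes f L^2(A)$, with the diagonal flow. We call the passage to $A \langle \mc{H}(e,f) \rangle$ \emph{adjoining an arrow $c$ from $f$ to $e$}. We denote the result by $A \langle c \rangle$, and write $a c b$ for $c(a \otimes b)$. The covariances are
\begin{equation}
\label{cov}
\begin{split}
E[(a c b)^\ast y (a' c b')] &= \Tr[a^\ast y a'] \, b^\ast b', \\
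E[(a c b) y (a' c b')^\ast] &= \Tr[b y b'^\ast] \, a a'^\ast.
\end{split}
\end{equation}
They depend on $y$ only through traces. So several arrows may be adjoined simultaneously, or one after another in any order, with the same result.

\subsection{A model}
Let $\mc{S}_1, \mc{S}_2, \mc{S}_3$ be copies of $\mc{S}$. Let $K = L^2(\R) \otimes \ell^2$, and let $\mathbb{B}(\cdot)$ denote the algebra of bounded operators with its usual trace. Put
\begin{equation*}
A_0 = \bigl( \mathbb{B}(\C \oplus K) \bar\otimes \mc{S}_1 \bigr) \oplus \mc{B}.
\end{equation*}
The flow acts by translations on $K$ and $\mc{B}$, trivially on $\C$, and as before on $\mc{S}_1$. Let $p$ and $q'$ be the projections onto $\C$ and $K$, and $q$ the unit of $\mc{B}$. They are invariant, and $\Tr[p] = 1$. Let $D$ be multiplication by the time variable, acting under both $q$ and $q'$. Then $\sigma_t(g(D)) = g(D - t)$.

Adjoin to $A_0$ an arrow $c$ from $p$ to $q$, two arrows $c', c''$ from $p$ to $q'$, and an arrow $\zeta$ from $q'$ to $q$. Call the result $\widetilde{A}$.

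\begin{Lemma}
\label{lem:model}
The flow $p \widetilde{A} p$ is isomorphic to $\mc{L}(0,B) \ast \mc{S}_1 \ast \mc{S}_2 \ast \mc{S}_3$. Under this isomorphism, $X(f) = c^\ast f c - \Tr[f] p$ for integrable $f \in \mc{B}$, and $\mc{S}_1 \ast \mc{S}_2 = p A_0 \langle c' \rangle p$.
\end{Lemma}
\begin{proof}
Since $q$ is central in $A_0$, the corner $p A_0 \langle c \rangle p$ is generated by $p A_0 p = \mc{S}_1$ and the elements $c^\ast f c$. By \eqref{cov} and the Wick formula, these are free from $\mc{S}_1$ and have the free cumulants $\Tr[f_1 \cdots f_n]$. So this corner is $\mc{S}_1 \ast \mc{L}(0,B)$. The matrix entries of an arrow from $p$ to $q'$ form a circular system indexed by $K$, free from the previous corner. So each such arrow replaces the corner by its free product with a copy of $\mc{S}$. With $A = A_0 \langle c, c' \rangle$, it remains to show that $A \langle c'' \rangle \cong A \langle c'', \zeta \rangle$ over $A$. For this it is enough that, as equivariant $A$-bimodules,
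\begin{equation}
\label{swindle}
\mc{H}(q, q') \oplus \mc{H}(q', p) \cong \mc{H}(q', p).
\end{equation}

Let $a \in \mc{B}$ be a nonzero projection with $\Tr[a] \leq 1$. In the corner under $a$, the element $(ac)(ac)^\ast$ has a Marchenko--Pastur law with no atom at $0$. By the polar decomposition,
\begin{equation}
\label{subeq}
a \text{ is equivalent to a subprojection of } p.
\end{equation}
Hence $p$ has central support $1$ in $A$. So there is a bimodule isometry $V$, not necessarily equivariant, from $\mc{H}(q,q')$ into $\mc{H}' = \mc{H}(p,p)^{\oplus \infty}$. Let $U_t$ and $U_t'$ be the flows on these two bimodules. Let $M$ be right multiplication by $\chf_{[0,1)}(D)$ on the first tensor factor of $\mc{H}(q,q')$. It is a bimodule map, and $\int U_t M U_{-t} \, dt = 1$. Then
\begin{equation*}
\xi \mapsto \bigl( t \mapsto U_t' V M U_{-t} \xi \bigr)
\end{equation*}
is an equivariant bimodule isometry from $\mc{H}(q,q')$ into $L^2(\R) \otimes \mc{H}'$. The latter is isomorphic to $\mc{H}(q', p)$, and also to its own countable multiple. It therefore absorbs each of its direct summands, which proves \eqref{swindle}.
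\end{proof}

\subsection{Matching}
Consider the invariant elements $y$ of the corner of $A_0 \langle \zeta \rangle$ under $q + q'$. Put
\begin{equation*}
\norm{y}_T^2 = T[y^\ast y] = \norm{y \chf_{[0,1)}(D)}_2^2.
\end{equation*}
By invariance, $\norm{\chf_{[j,j+1)}(D) y \chf_{[0,1)}(D)}_2 = \norm{\chf_{[0,1)}(D) y \chf_{[-j,1-j)}(D)}_2$. Summing the squares over $j$ gives $\norm{y}_T = \norm{y^\ast}_T$. So $T$ is a faithful normal trace on the algebra of invariant elements, the trace per unit time. If $\norm{y}_T < \infty$, then by uniqueness of the translation-invariant measure
\begin{equation}
\label{dens}
\norm{y g(D)}_2 = \norm{g(D) y}_2 = \norm{y}_T \norm{g}_2 .
\end{equation}

Fix a real Lipschitz function $\chi$ with compact support and $\norm{\chi}_2 = 1$, and let $\chi_u$ denote its translates. Define
\begin{equation*}
\beta(y) = \norm{\chi(D) y - y \chi(D)}_2 .
\end{equation*}
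This measures how far $y$ displaces time. We have
\begin{equation}
\label{beta}
\beta(y) \leq 2 \norm{y}_T, \qquad \beta(y^\ast) = \beta(y), \qquad \beta(y y') \leq \beta(y) \norm{y'} + \norm{y} \beta(y').
\end{equation}
Let $q_1' \leq q'$ be the projection onto the first copy of $L^2(\R)$ in $K$. The first lemma produces the approximate point process, and the second matches it with the jumps.

\begin{Lemma}
\label{lem:point}
For all $\lambda, \eps > 0$ there is an invariant projection $e \leq q_1'$ in $A_0$ with $T[e] = \lambda$ and $\beta(e) < \eps$.
\end{Lemma}
\begin{proof}
We work in $q_1' A_0 q_1' = \mathbb{B}(L^2(\R)) \bar\otimes \mc{S}_1$. For $R > \pi \lambda$, let $P$ be the projection onto the frequencies in $[-R,R]$. It is the convolution with $k_R(u) = \sin(Ru) / \pi u$, and $\norm{k_R}_2^2 = R/\pi$. Let $e_0 \in \mc{S}_1$ be the upper spectral projection, of trace $\pi \lambda / R$, of a Brownian increment over $[0,L)$. By scaling, $\norm{\sigma_u(e_0) - e_0}_2 \to 0$ as $L \to \infty$ for each $u$. Let $F$ be multiplication by the function $t \mapsto \sigma_t(e_0)$. It is an invariant projection commuting with $D$. Put $h = PFP$.

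Computing with integral kernels, we get $T[h] = \phi[e_0] \norm{k_R}_2^2 = \lambda$ and
\begin{gather*}
\beta(h)^2 \leq 4 \norm{(\chi(D) P - P \chi(D)) F}_2^2 = \frac{4 \pi \lambda}{R} \int k_R(u)^2 \norm{\chi - \chi_u}_2^2 \, du, \\
T[h - h^2] = \norm{(1-P) F P}_T^2 \leq \int k_R(u)^2 \norm{\sigma_u(e_0) - e_0}_2^2 \, du =: \eps'.
\end{gather*}
The first integral is bounded uniformly in $R$, since $\abs{k_R(u)} \leq 1/\abs{u}$. Fix $R$ so that $\beta(h) < \eps/2$. By dominated convergence, $\eps' \to 0$ as $L \to \infty$. The projection $e' = \chf_{(1/2, 1]}(h)$ satisfies $\norm{e' - h}_T^2 \leq \eps'$ and $\abs{T[e'] - \lambda} \leq 2 \eps'$.

The invariant elements include the Fourier multipliers. So $q_1'$, which has infinite trace $T$, is a sum of invariant projections of arbitrarily small trace, and there are no minimal invariant projections. We can therefore add to $e'$, or remove from it, a projection of trace at most $2 \eps'$, and obtain $e$ with $T[e] = \lambda$. By \eqref{beta}, $\beta(e) < \eps$ for large $L$.
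\end{proof}

\begin{Lemma}
\label{lem:match}
Let $b \in B$ be a nonzero projection of finite trace, and $\eps > 0$. There is an invariant partial isometry $v \in A_0 \langle \zeta \rangle$ such that $v v^\ast = 1 \otimes b \in \mc{B}$, $v^\ast v \in q_1' A_0 q_1'$, and $\beta(v) < \eps$.
\end{Lemma}
\begin{proof}
Let $\lambda = \tr[b]$ and $\tilde{b} = 1 \otimes b$, so that $T[\tilde{b}] = \lambda$. For $\eps_1 > 0$, take $e$ from Lemma~\ref{lem:point} with $\beta(e) < \eps_1$. Take a bounded real function $\kappa$ supported in $[-\eps_1, \eps_1]$, with $\norm{\kappa}_2^2 = 1/\lambda$. Over $A_0$ we have $\mc{H}(q,q') = L^2(\R; L^2(B) \otimes q' L^2(A_0))$. For a bounded interval $I$, consider the vector
\begin{equation*}
\xi_I(t) = \chf_I(t) \, b \otimes \kappa(D - t) e.
\end{equation*}
By \eqref{cov} and \eqref{dens}, it is bounded, with
\begin{equation*}
E[\zeta(\xi_I)^\ast \zeta(\xi_I)] = \lambda \int_I e \kappa(D-t)^2 e \, dt \leq e, \qquad E[\zeta(\xi_I) \zeta(\xi_I)^\ast] = \chf_I \otimes b.
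\end{equation*}
So $\norm{\zeta(\xi_I)} \leq 2$, and there is a unique bounded $z = qz$ with $\chf_I(D) z = \zeta(\xi_I)$ for all $I$. It is invariant, $z = \tilde{b} z e$, $E[z^\ast z] = e$ and $E[z z^\ast] = \tilde{b}$. The Wick formula now gives
\begin{equation*}
E[(z^\ast z)^n] = C_n e, \qquad E[(z z^\ast)^n] = C_n \tilde{b},
\end{equation*}
where $C_n$ are the Catalan numbers. So with respect to $T/\lambda$, both $z^\ast z$ and $z z^\ast$ have the Marchenko--Pastur law of parameter $1$, which has no atom at $0$. The partial isometry $v$ in the polar decomposition of $z$ is thus invariant, with $v^\ast v = e$ and $v v^\ast = \tilde{b}$.

The commutator $\chi(D) z - z \chi(D)$ is the circular element of the vector
\begin{equation*}
t \mapsto b \otimes \Bigl( (\chi(t) - \chi(D)) \kappa(D-t) e + \kappa(D-t) \bigl( \chi(D) e - e \chi(D) \bigr) \Bigr).
\end{equation*}
By \eqref{dens}, the squared norm of the first summand is $\lambda^2 \int \kappa(u)^2 \norm{\chi - \chi_u}_2^2 \, du$. That of the second is $\beta(e)^2$. Hence $\beta(z) \to 0$ as $\eps_1 \to 0$.

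The law of $z^\ast z$ does not depend on $\eps_1$. So there is a polynomial $Q$, independent of $\eps_1$, with $\norm{v - z Q(z^\ast z)}_T < \eps/4$. By \eqref{beta}, $\beta(v) \leq \eps/2 + C_Q \beta(z)$, and this is less than $\eps$ for small $\eps_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jumps}]
Let $B_0 \subset B$ be a finite-dimensional $\ast$-subalgebra whose unit has finite trace, with matrix units $b^j_{kl}$. We regard these as constant functions in $\mc{B}$. Let $\eps > 0$. We claim that $\mc{L}(0,B) \ast \mc{S}_1 \ast \mc{S}_2 \ast \mc{S}_3$ has an automorphism $\theta$ with
\begin{equation}
\label{claim}
\dist \bigl( \theta(X(\chi \otimes b^j_{kl})), \mc{S}_1 \ast \mc{S}_2 \bigr) < \eps \qquad \text{for all } j, k, l.
\end{equation}

Let $v_j$ be given by Lemma~\ref{lem:match} for the projection $b^j_{11}$, and put $e_j = v_j^\ast v_j$. Assign to each pair $(j,k)$ its own copy of $L^2(\R)$ in $K$, and let $s_{jk} \in A_0$ be the matrix unit taking that copy to the first one. Then $v = \sum_{j,k} b^j_{k1} v_j s_{jk}$ is an invariant partial isometry, with $v v^\ast = 1 \otimes 1_{B_0}$ and $v^\ast v \leq q'$. So
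\begin{equation*}
u = v + v^\ast + (q + q' - v v^\ast - v^\ast v)
\end{equation*}
is an invariant unitary in the corner of $A = A_0 \langle \zeta, c'' \rangle$ under $q + q'$. For $f = \chi \otimes b^j_{kl}$,
\begin{equation}
\label{near}
u^\ast f u = s_{jk}^\ast v_j^\ast \chi(D) v_j s_{jl}, \qquad \norm{u^\ast f u - s_{jk}^\ast e_j \chi(D) s_{jl}}_2 \leq \beta(v_j) < \eps.
\end{equation}

The algebra $\widetilde{A}$ is obtained from $A$ by adjoining the single arrow $\hat{c} = c + c'$ from $p$ to $q + q'$. The map $a \otimes a' \mapsto a u \otimes a'$ is an equivariant unitary of the corresponding bimodule. It induces an automorphism $\theta$ of $\widetilde{A}$ which fixes $A$ and takes $\hat{c}$ to $u \hat{c}$. Since $\theta(p) = p$, it restricts to the flow of Lemma~\ref{lem:model}.

For integrable $y$ in the corner of $A$ under $q + q'$, put $\Pi(y) = \hat{c}^\ast y \hat{c} - \Tr[y] p$. By the Wick formula $\norm{\Pi(y)}_2 = \norm{y}_2$, so $\Pi$ extends to an isometry on $L^2$. We have $\theta(\Pi(y)) = \Pi(u^\ast y u)$ and $\Pi(f) = X(f)$. For $y \in L^2(q' A_0 q')$, Lemma~\ref{lem:model} shows that $\Pi(y) \in L^2(\mc{S}_1 \ast \mc{S}_2)$. So \eqref{near} implies \eqref{claim}.

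Since $B$ is injective, by Connes' theorem \cite{Con76} it has an increasing sequence of subalgebras $B_n$ of the above kind whose union is dense in $L^2(B)$. For abelian $B$ this is elementary. Write $\mc{S} = \mc{L}(n,0) \ast \mc{S}_1 \ast \mc{S}_2 \ast \mc{S}_3$, where $\mc{L}(n,0)$ is generated by the first $n$ coordinates. Apply the claim to $B_n$ with a sufficiently small $\eps$, and extend $\theta$ by the identity on $\mc{L}(n,0)$. We obtain automorphisms $\theta_n$ of $\mc{L}(0,B) \ast \mc{S}$ which converge to the identity on $\mc{S}$, and such that $\dist(\theta_n(X(\chi \otimes b)), \mc{S}) \to 0$ for all $b \in \bigcup B_n$. The translates of $\chi$ span a dense subspace of $L^2(\R)$, because $\hat\chi$ is nonzero almost everywhere. So Lemma~\ref{lem:inter} applies with $\mc{N} = \mc{S}$.
\end{proof}

\subsection{Non-injective jumps}
The algebra of $\mc{S}$ is the free group factor $L(\mathbb{F}_\infty)$ \cite{VDN92}. By Ozawa's theorem \cite{Oza04}, the relative commutant of any diffuse subalgebra of $L(\mathbb{F}_\infty)$ is injective. The same then holds in each of its corners.

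\begin{proof}[Proof of Proposition \ref{prop:solid}]
Choose a projection $b \in B$ of finite trace such that $bBb$ is not injective, and an interval $I$ with $\abs{I} \tr[b] \leq 1$. The proof of \eqref{subeq} takes place in $(\C p \oplus \mc{B}) \langle c \rangle$, whose corner under $p$ is $\mc{L}(0,B)$. Applied to $a = \chf_I \otimes b$, it embeds $L^\infty(I) \bar\otimes bBb$ into a corner of $\mc{L}(0,B) \subset \mc{L}(d,B)$. In that corner, the relative commutant of the diffuse algebra $L^\infty(I)$ contains $bBb$, and so is not injective.
\end{proof}

\begin{Remark}
For non-injective $B$, Propositions~\ref{prop:brown} and \ref{prop:jumps} still show that the flow $\mc{L}(d,B)$ depends neither on $d$ nor on the injective direct summand of $B$. We do not know which further invariants of $B$ it retains.
\end{Remark}

\end{document}
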